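\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\allowdisplaybreaks

\title{A spectral sampling Lov\'asz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of sampling a random satisfying assignment of a constraint satisfaction problem (CSP). If constraints are violated with probability at most $p$ and the dependency degree is $\Delta$, then solutions exist for $p\Delta\lesssim 1$, while the worst-case threshold for sampling is now known to be $p\Delta^2\lesssim 1$.

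We replace the latter condition by a spectral one. Let $p_C$ and $|C|$ be the violation probability and the number of variables of a constraint $C$. We give a polynomial time sampler and an FPRAS whenever the matrix with off-diagonal entries
\[M_{uv}=\Big(\sum_{C\ni u,v}16^{|C|}p_C\Big)^{1/2}\]
has operator norm at most $1$. For arbitrary constraints of bounded width, this contains the regime $p\Delta^2\lesssim1$ and goes polynomially beyond it. In particular, we can sample:
\begin{itemize}
\item Solutions of planar CSPs with $p\Delta\lesssim 1$, which is the threshold for existence.
\item Solutions of CSPs with an $\alpha$-degenerate primal graph and $p\Delta\alpha\lesssim1$. This is optimal up to a constant factor for every large $\alpha$, unless $\mathbf{NP}=\mathbf{RP}$.
\item Proper $q$-colorings of $k$-uniform hypergraphs with maximum degree $d$ and an $\alpha$-degenerate primal graph, for all $k$ and $q\geq 2^{11}(d\alpha)^{1/(k-1)}$.
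\end{itemize}
Correlations need not decay in this regime. The proof is instead a canonical path argument for a Markov chain which carries a path of defects through the instance. Observed only at its visits to solutions, this chain mixes rapidly under an ordinary local lemma condition. The spectral condition is needed only to bound the time between visits.
\end{abstract}

\maketitle

\section{Introduction}
Let $(X_v)_{v\in V}$ be independent random variables, and let $\mc C$ be a family of constraints, where $C\in\mc C$ is a condition on the variables in a set $\on{vbl}(C)\subseteq V$. Suppose that each constraint is violated with probability at most $p$ and shares a variable with at most $\Delta$ constraints, itself included. The Lov\'asz Local Lemma (LLL) \cite{EL} shows that there is a satisfying assignment if
\begin{equation}\label{eqn:LLL}
e\cdot p\cdot \Delta\le 1,
\end{equation}
and the algorithm of Moser and Tardos \cite{MT} finds one efficiently.

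The sampling LLL asks for a sample from the product distribution conditioned on satisfying every constraint. Bez\'akov\'a et al.~\cite{BGGGS} and Galanis, Guo, and Wang \cite{GGW} showed that this is intractable once $p\Delta^2$ exceeds a constant. Algorithms under polynomial conditions on $p$ and $\Delta$ go back to Moitra \cite{Moi}. Markov chains on a projected space \cite{FGYZ,FHY} led Jain, Pham, and Vuong \cite{JPV} to the condition $p\Delta^{7.043}\lesssim1$ for atomic constraints, and to an exponent close to $3$ for wide constraints on large alphabets. He, Wang, and Yin \cite{HWY} obtained the exponent $5$ for general constraints, and Wang and Yin \cite{WY} obtained $2+o(1)$ for atomic constraints on large alphabets. Finally, Liu, Wang, Yin, Zhang, and Zhou \cite{LWYZZ} gave counting and sampling algorithms for arbitrary constraints under
\begin{equation}\label{eqn:quadratic}
4e\cdot p\cdot\Delta^2\le1.
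\end{equation}
Samplers in this regime, and asymmetric versions of \eqref{eqn:quadratic}, are also due to Jain, Mizgerd, and Pham \cite{JMP} and to Achlioptas \cite{Ach}.

This settles the problem in terms of $p$ and $\Delta$ alone, up to a constant. It does not say which feature of an instance accounts for the gap between \eqref{eqn:LLL} and \eqref{eqn:quadratic}. The analyses in \cite{LWYZZ,JMP,Ach} sum over all constraints within distance two of a given one, and so they lose the second factor of $\Delta$ even on a tree.

For pairwise spin systems, Hayes \cite{Hay} showed that the maximum degree in Dobrushin's condition can be replaced by an operator norm; see also \cite{DGJ,Eft}, and \cite{GZ} for recent work on planar graphs. Conditions of Dobrushin type concern influences under the worst assignment to the other variables. They do not apply to general instances of the LLL, where a variable may be frozen by its neighbors and the solution space may be disconnected.

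\subsection{Our results}
We prove a spectral criterion which involves only the violation probabilities. Throughout, every variable has a finite domain with rational probabilities, and every constraint is given by its list of forbidden assignments. We write $p_C$ for the probability that $C$ is violated, $v\in C$ for $v\in\on{vbl}(C)$, and $|C|=|\on{vbl}(C)|$. Constraints on one variable can be absorbed into its domain, so we assume that $|C|\ge2$. The \emph{width} of a CSP is $\max_C|C|$. We denote by $\mu$ the product distribution conditioned on satisfying all constraints.

\begin{definition}
The \emph{interaction matrix} of a CSP is the symmetric $V\times V$ matrix $M$ with zero diagonal and
\[M_{uv}=\Big(\sum_{C\ni u,v}16^{|C|}p_C\Big)^{1/2}\qquad(u\ne v).\]
We write $\|M\|$ for its operator norm on $\ell^2(V)$.
\end{definition}

\begin{theorem}\label{thm:spectral}
Every CSP with $\|M\|\le1$ is satisfiable. There is a randomized algorithm which, given such a CSP and $\epsilon\in(0,1/2)$, runs in expected time polynomial in the size of the input and $\log(1/\epsilon)$, and outputs a satisfying assignment whose distribution $\mu_{\on{alg}}$ satisfies
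\[(1-\epsilon)\mu(x)\le\mu_{\on{alg}}(x)\le(1+\epsilon)\mu(x)\quad\text{for all }x.\]
The polynomial does not depend on the degrees, the width, or the domain sizes.
\end{theorem}

\begin{remark}
If the width is $k$, then every row of $M$ has sum at most $k4^k\sqrt p\,\Delta$. So for bounded width, Theorem~\ref{thm:spectral} contains \eqref{eqn:quadratic} up to a constant. It improves on \eqref{eqn:quadratic} in two independent ways. The largest row sum is replaced by the operator norm, and the constraints on a given pair of variables are added before the square root is taken.
\end{remark}

\begin{remark}
The factor $16^{|C|}$ costs a constant factor in the size of each alphabet. We have not been able to remove it. For wide constraints on small alphabets, and in particular for Boolean $k$-CNF formulas, Theorem~\ref{thm:spectral} does not improve on \cite{LWYZZ}.
\end{remark}

The next corollary makes both gains explicit. The \emph{primal graph} of a CSP joins two variables if they occur in a common constraint. A graph is \emph{$\alpha$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most $\alpha$. The \emph{load} of a CSP is
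\[\sigma=\max_{v\in V}\sum_{C\ni v}p_C\le p\Delta.\]

\begin{corollary}\label{cor:degenerate}
The conclusion of Theorem~\ref{thm:spectral} holds for every CSP of width at most $k$ with an $\alpha$-degenerate primal graph and
\[\sigma\cdot\alpha\le (4k\cdot16^k)^{-1}.\]
\end{corollary}

For bounded width, solutions exist when $\sigma\lesssim1$. Corollary~\ref{cor:degenerate} says that sampling costs at most a further factor of $\alpha$, which can be much smaller than $\Delta$. Known hardness results show that this factor is necessary.

\begin{proposition}\label{prop:hard}
Suppose that $\mathbf{NP}\ne\mathbf{RP}$, and let $\alpha$ be any sufficiently large integer. There is neither an FPRAS nor a polynomial time approximate sampler for CSPs of width $2$ with an $\alpha$-degenerate primal graph, $\sigma\alpha\le10$, and $\|M\|\le50$.
\end{proposition}

\begin{remark}
Corollary~\ref{cor:degenerate} also gains on regular instances. Place arbitrary constraints on the $k$-cliques of a graph of maximum degree $\alpha$ in which each vertex lies in $\Theta(\alpha^{k-1})$ such cliques, for instance a high power of a lattice. The condition then becomes $p\Delta^{1+1/(k-1)}\lesssim1$.
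\end{remark}

We record two special cases. A CSP is \emph{planar} if its bipartite variable--constraint incidence graph is planar.

\begin{corollary}\label{cor:planar}
The conclusion of Theorem~\ref{thm:spectral} holds for every planar CSP of width at most $k$ with $p\Delta\le(12k^3\cdot16^k)^{-1}$.
\end{corollary}

\begin{remark}
Forbidding each assignment to two uniform variables by a separate constraint gives an unsatisfiable planar CSP with $p\Delta=1$. Thus, for planar CSPs of bounded width, the thresholds for existence and for sampling have the same order.
\end{remark}

\begin{corollary}\label{cor:coloring}
Let $H$ be a $k$-uniform hypergraph, $k\geq2$, with maximum vertex degree $d$ and an $\alpha$-degenerate primal graph. If $q\ge2^{11}(d\alpha)^{1/(k-1)}$, then the conclusion of Theorem~\ref{thm:spectral} holds for the uniform distribution on the $q$-colorings of $H$ with no monochromatic edge.
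\end{corollary}

\begin{remark}
Condition \eqref{eqn:LLL} requires $q\gtrsim d^{1/(k-1)}$, and \eqref{eqn:quadratic} requires $q\gtrsim d^{2/(k-1)}$. One can always take $\alpha\le(k-1)d$, so Corollary~\ref{cor:coloring} interpolates between the two. It matches the first up to an absolute constant whenever $\alpha\le2^k$.
\end{remark}

\subsection{Approximate counting}\label{sub:counting}
Theorem~\ref{thm:spectral} gives an FPRAS for the probability $Z$ that all constraints are satisfied. Deleting constraints decreases $M$ entrywise, and so does not increase $\|M\|$. Order the $m$ constraints, and write $Z$ as the product of the probabilities that each one holds given that the earlier ones do. By Lemma~\ref{lem:LLL} below, every factor is at least $1/2$. Hence $O(m^2\delta^{-2}\log(2m))$ samples estimate a given factor to relative error $\delta/(4m)$ with probability at least $1-1/(4m)$. The product of the estimates is then within a factor $1\pm\delta$ of $Z$ with probability at least $3/4$.

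\subsection{Techniques}\label{sub:techniques}
The hypothesis $\|M\|\le 1$ does not imply spatial mixing. Consider a tree of degree $d$ with uniform variables in $[q]$, where $q=\lceil32\sqrt d\rceil$, and forbid two adjacent variables from both taking the value $1$. Then $\|M\|\le1$. This is the hard-core model with fugacity of order $d^{-1/2}$, far above the uniqueness threshold of about $e/d$. We therefore do not argue through decay of correlations.

We use the method of Jerrum and Sinclair \cite{JS} for matchings, in which two configurations are exchanged piece by piece and each serves as an encoding for the other. McQuillan \cite{McQ} extended this method to windable Holant problems, and Dyer, Greenhill, and M\"uller \cite{DGM} applied it to independent sets in graphs of bounded bipartite pathwidth. Exchanging clusters between two independent samples also underlies the uniqueness criterion of van den Berg \cite{vdB}. In the setting of the LLL, the coupling of Wang and Yin \cite{WY} is related, and it too loses a factor exponential in the width.

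Given two solutions, call a constraint \emph{active} if some coordinatewise mixture of the two violates it. The clusters of active constraints can be exchanged separately, but they may be polynomially large and need not resemble paths or trees. Our first observation is that any cluster can be exchanged in such an order that, at every moment, all violated constraints touch a single \emph{induced path}. We let the Markov chain carry this path, together with a second value for each variable on it. The congestion is then polynomial with no spectral assumption (Proposition~\ref{prop:gap}). A chain with auxiliary states is also analyzed through a flow in \cite{JMP}. That flow is signed and comes from the $2$-tree expansion of \cite{LWYZZ}; ours uses neither inclusion--exclusion nor $2$-trees.

It remains to bound the total weight of the auxiliary states, which is a first moment over paths. The odd edges of an induced path are disjoint, and so are the even edges. The geometric mean of the two resulting bounds produces the square roots in $M$. For this to work when many constraints contain the same pair of variables, we build the paths from minimal \emph{heavy} subsets of constraints, a device in the spirit of the high-degree sets in the container method \cite{ST}. Minimality ensures that, given the even edges, the expected number of choices for each odd edge is small (Lemma~\ref{lem:links}). The sum over paths is then a power series in $M$.

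\subsection{Organization}
Section~\ref{sec:prelims} collects facts about the LLL and about Markov chains. Section~\ref{sec:witness} defines witness paths and bounds their expected number. Section~\ref{sec:algorithm} describes the algorithm and deduces Theorem~\ref{thm:spectral} from Proposition~\ref{prop:gap}, which is proved in Section~\ref{sec:paths}. The corollaries and Proposition~\ref{prop:hard} are proved in Section~\ref{sec:finish}.

\section{Preliminaries}\label{sec:prelims}
\subsection{Constraint satisfaction problems}
Let $\Phi$ be a CSP with $n\ge2$ variables $V$ and constraints $\mc C$. The variable $v$ has a distribution $\pi_v$ with full support on its domain $\Omega_v$. For an assignment $y$ to a set $R\subseteq V$, put $\pi(y)=\prod_{v\in R}\pi_v(y_v)$. Let $\pi_{\min}$ be the least value of $\pi$ on a full assignment; then $\log(1/\pi_{\min})$ is polynomial in the size of the input.

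A constraint $C$ is \emph{atomic} if it forbids exactly one assignment $\boldsymbol C$ to its variables. Splitting every constraint into atomic ones changes neither $\mu$ nor $M$. We therefore assume until Section~\ref{sec:finish} that all constraints are atomic, and we let $m$ be their number. We write $S\subseteq C$ for $S\subseteq\on{vbl}(C)$, and say that $C$ \emph{meets} $R$ if $\on{vbl}(C)\cap R\neq\emptyset$.

For $\mc D\subseteq\mc C$, let $\mu_{\mc D}$ be $\pi$ conditioned on satisfying $\mc D$. For $R\subseteq V$, let $Z_R$ be the $\pi$-probability of satisfying every constraint which does not meet $R$. Thus $Z_\emptyset=Z$.

\subsection{Lov\'asz Local Lemma}
We use the LLL in the following form, which is what its standard inductive proof gives.

\begin{theorem}[\cite{EL}; see the proof of {\cite[Lemma~5.1.1]{AS}}]\label{thm:LLL}
Suppose that there are $a_C\in[0,1)$ such that $p_C\le a_C\prod_{C'}(1-a_{C'})$ for every $C$, where $C'$ ranges over the other constraints sharing a variable with $C$. Then $Z>0$, and $\mu_{\mc D}[C\text{ is violated}]\le a_C$ for all $\mc D\subseteq\mc C$ and $C\in\mc C\setminus\mc D$.
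\end{theorem}

Fix $\beta=21/20$ for the rest of the paper. We will work with the local lemma condition
\begin{equation}\label{eqn:load}
\sum_{C\ni v}\beta^{|C|}p_C\le\frac1{21}\quad\text{for all }v\in V.
\end{equation}
If $\|M\|\le1$, then for every $v$,
\begin{equation}\label{eqn:row}
\sum_{C\ni v}16^{|C|}p_C\le\sum_{u}M_{uv}^2\le\|M\|^2\le1.
\end{equation}
This implies \eqref{eqn:load}, since $|C|\geq 2$ and $(\beta/16)^2\le1/21$.

\begin{lemma}\label{lem:LLL}
Suppose that \eqref{eqn:load} holds. Then $Z>0$, and:
\begin{enumerate}[(1)]
\item $\mu_{\mc D}[C\text{ is violated}]\le\beta^{|C|}p_C\le 1/21$ for all $\mc D\subseteq\mc C$ and $C\in\mc C\setminus\mc D$.
\item $Z_R\le\beta^{|R|}Z$ for all $R\subseteq V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a_C=\beta^{|C|}p_C$. By \eqref{eqn:load}, $\prod_{C\ni v}(1-a_C)\ge20/21=\beta^{-1}$ for every $v$. Hence
\[\prod_{C\text{ meets }R}(1-a_C)\ge\beta^{-|R|}\quad\text{for all }R\subseteq V.\]
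The case $R=\on{vbl}(C)$ verifies the hypothesis of Theorem~\ref{thm:LLL}, which gives $Z>0$ and (1). For (2), impose the constraints meeting $R$ one at a time. By (1), $Z/Z_R$ is at least the displayed product.
\end{proof}

\subsection{Induced Markov chains}
Let $P$ be an irreducible Markov chain on a finite set $\Lambda$, reversible with respect to positive weights $w$, and let $\emptyset\neq\Lambda_0\subseteq\Lambda$. Let $\tau$ be the first time $t\ge1$ at which the chain is in $\Lambda_0$. The \emph{induced chain} $Q$ on $\Lambda_0$ moves from $x$ to the position at time $\tau$ of the chain started at $x$. Let $\nu$ be the probability measure on $\Lambda_0$ proportional to $w$.

\begin{lemma}\label{lem:induced}
The chain $Q$ is reversible with respect to $\nu$, and $\E_\nu[\tau]=w(\Lambda)/w(\Lambda_0)$. Every $f:\Lambda_0\to\mathbb R$ has an extension $F:\Lambda\to\mathbb R$ such that
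\[\sum_{\{s,s'\}}w(s)P(s,s')\big(F(s)-F(s')\big)^2=w(\Lambda_0)\,\langle f,(I-Q)f\rangle_\nu,\]
where the sum is over unordered pairs of states.
\end{lemma}
\begin{proof}
Reversibility follows by reversing excursions, and the expression for $\E_\nu[\tau]$ is Kac's formula (see \cite[Chapter~21]{LP}). Let $F(s)$ be the expected value of $f$ at the first visit to $\Lambda_0$ at a time $t\ge0$, starting from $s$. Then $PF=F$ outside $\Lambda_0$ and $PF=Qf$ on $\Lambda_0$. By reversibility, the left hand side equals $\sum_sw(s)F(s)(F-PF)(s)$, and the identity follows.
\end{proof}

We also use the following standard bound (see \cite[Chapter~12]{LP}). If $Q$ has holding probabilities at least $1/2$ and spectral gap at least $g$, then
\begin{equation}\label{eqn:uniform}
\left|\frac{Q^T(x,x')}{\nu(x')}-1\right|\le\frac{e^{-gT}}{\min_z\nu(z)}\quad\text{for all }x,x'\in\Lambda_0.
\end{equation}

\section{Witness paths}\label{sec:witness}
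\subsection{Heavy sets and links}
Let $x,y$ be two assignments. A constraint $C$ is \emph{active} for $(x,y)$ if $\boldsymbol C(v)\in\{x_v,y_v\}$ for every $v\in C$. If $C$ is not active, then it is satisfied by every assignment which takes each coordinate from $x$ or from $y$.

In this section, $\p$ and $\E$ refer to a pair $(X,Y)$ of independent samples from $\pi$, and $\mc F_S$ is the $\sigma$-algebra generated by $(X_v,Y_v)_{v\in S}$. Note that $\p[C\text{ is active}]\le2^{|C|}p_C$. For $S\subseteq V$ with $|S|\ge2$, define
\[h_S=\sum_{C\supseteq S}\omega(|C|,|S|)\cdot\p[C\text{ is active}\mid\mc F_S],\qquad\text{where }\ \omega(c,s)=6^{c-s}\binom cs^{-1}.\]
Explicitly, the conditional probability takes the value
\[\prod_{v\in S}\mathbf 1\big[\boldsymbol C(v)\in\{x_v,y_v\}\big]\prod_{v\in \on{vbl}(C)\setminus S}\Big(1-\big(1-\pi_v(\boldsymbol C(v))\big)^2\Big)\]
at $(x,y)$. So $h_S(x,y)$ depends only on the unordered pairs $\{x_v,y_v\}$ with $v\in S$.

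\begin{definition}
A set $S$ with $|S|\ge2$ is \emph{heavy} for $(x,y)$ if $h_S(x,y)\ge1$. For distinct $u,v\in V$, a \emph{$uv$-link} is a heavy set which contains $u$ and $v$ and has no proper heavy subset containing both.
\end{definition}

Every heavy set is contained in some constraint. Since $\omega(c,c)=1$, the set $\on{vbl}(C)$ is heavy whenever $C$ is active. The weights $\omega$ are chosen so that the following estimates hold for constraints of all sizes at once.

\begin{lemma}\label{lem:links}
Let $u,v\in V$ be distinct.
\begin{enumerate}[(1)]
\item $\displaystyle\sum_{S\ni u,v}6^{|S|}\,\p[S\text{ is heavy}]\le\frac9{16}M_{uv}^2$.
\item For every set $U\ni u,v$, we have pointwise
\[\sum_{S\supseteq U}\beta^{2|S\setminus U|}\,\p[S\text{ is a }uv\text{-link}\mid\mc F_U]\le(5/4)^{|U|+1}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use $\mathbf 1[S\text{ is heavy}]\le h_S$ and the identity
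\begin{equation}\label{eqn:binomial}
\binom{c-t}{s-t}\,\omega(c,s)=\omega(c,t)\binom st\,6^{-(s-t)}\qquad(t\le s\le c).
\end{equation}

For (1), expand $\E[h_S]$ as a sum over constraints. By \eqref{eqn:binomial} with $t=2$, a constraint $C\ni u,v$ of size $c$ contributes at most
\[2^cp_C\sum_{s=2}^c6^s\binom{c-2}{s-2}\omega(c,s)=12^cp_C\binom c2^{-1}\sum_{s=2}^c\binom s2=\frac{c+1}3\cdot12^cp_C.\]
This proves (1), because $\frac{c+1}{3}(3/4)^c\le9/16$ for all integers $c\ge2$.

For (2), note that $\mc F_U$ determines whether $U$ is heavy. If it is, then no proper superset of $U$ is a $uv$-link, and the sum is at most $1$. Otherwise $h_U<1$. Put $t=|U|$. By the tower property and \eqref{eqn:binomial}, the sum is at most
\begin{align*}
\sum_{S\supseteq U}\beta^{2|S\setminus U|}\,\E[h_S\mid\mc F_U]
&=\sum_{C\supseteq U}\p[C\text{ is active}\mid\mc F_U]\sum_{s=t}^{|C|}\beta^{2(s-t)}\binom{|C|-t}{s-t}\omega(|C|,s)\\
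&\le h_U\sum_{s\ge t}\binom st\Big(\frac{\beta^2}6\Big)^{s-t}=h_U\Big(1-\frac{\beta^2}6\Big)^{-(t+1)}.
\end{align*}
Since $\beta^2/6\le1/5$, this is at most $(5/4)^{t+1}$.
\end{proof}

\subsection{The expected number of witness paths}
For a sequence of sets $\gamma=(S_0,\dots,S_\ell)$, write $V(\gamma)=S_0\cup\dots\cup S_\ell$.

\begin{definition}\label{def:witness}
A sequence $\gamma=(S_0,\dots,S_\ell)$ with $\ell\ge0$ is a \emph{witness path} for $(x,y)$ if:
\begin{enumerate}[(W1)]
\item $S_i\cap S_j=\emptyset$ whenever $|i-j|\ge2$.
\item There are $u_0,\dots,u_\ell\in V$, with consecutive terms distinct, such that $S_0=\{u_0\}$ and $S_i$ is a $u_{i-1}u_i$-link for $1\le i\le\ell$.
\end{enumerate}
The empty sequence is also regarded as a witness path.
\end{definition}

Whether $\gamma$ is a witness path depends only on the unordered pairs $\{x_v,y_v\}$ with $v\in V(\gamma)$. By (W1), a witness path has at most $2n$ terms. Define
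\[\Xi(\Phi)=\sum_\gamma\beta^{2|V(\gamma)|}\,\p[\gamma\text{ is a witness path}].\]
Apart from \eqref{eqn:row}, the next proposition is our only use of the spectral hypothesis.

\begin{proposition}\label{prop:witness}
If $\|M\|\le1$, then $\Xi(\Phi)\le4n$.
\end{proposition}
\begin{proof}
Fix $\ell\ge1$ and $\mathbf u=(u_0,\dots,u_\ell)$ with consecutive terms distinct. Call $(S_1,\dots,S_\ell)$ \emph{compatible} if it satisfies (W1) and $u_{i-1},u_i\in S_i$ for all $i$. Let
\[\Sigma(\mathbf u)=\sum_{(S_1,\dots,S_\ell)\text{ compatible}}\beta^{2|S_1\cup\dots\cup S_\ell|}\,\p[S_i\text{ is a }u_{i-1}u_i\text{-link for all }i].\]
We claim that
\begin{equation}\label{eqn:one-walk}
\Sigma(\mathbf u)\le\beta^4\,2^{-\ell}\prod_{i=1}^\ell M_{u_{i-1}u_i}.
\end{equation}

Let $I$ consist of either the odd or the even elements of $[\ell]$, and let $J=[\ell]\setminus I$. Fix sets $(S_i)_{i\in I}$ which extend to a compatible sequence, and put
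\[R=\{u_0,u_\ell\}\cup\bigcup_{i\in I}S_i,\qquad R_j=\{u_{j-1},u_j\}\cup\bigcup_{i\in I,\ |i-j|=1}S_i\quad(j\in J).\]
The set $R$ contains every $u_i$. By (W1), every compatible extension satisfies
\[\{u_{j-1},u_j\}\subseteq S_j\cap R\subseteq R_j\quad\text{for all }j\in J.\]
Here we have used that $u_0\in S_j$ forces $j\le2$, in which case $u_0\in R_j$, and likewise for $u_\ell$. The sets $(S_j)_{j\in J}$ are pairwise disjoint, so
\[|S_1\cup\dots\cup S_\ell|=|R|+\sum_{j\in J}|S_j\setminus R|\le2+\sum_{i\in I}|S_i|+\sum_{j\in J}|S_j\setminus R|.\]

Now condition on $\mc F_R$. This determines the link events for $i\in I$, and the link events for $j\in J$ are conditionally independent. For $j\in J$, group the choices of $S_j$ according to $U=S_j\cap R$. Conditioning the $j$th event on $\mc F_R$ is the same as conditioning it on $\mc F_U$. Hence Lemma~\ref{lem:links}(2) gives
\begin{align*}
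\sum_{S_j}\beta^{2|S_j\setminus R|}\,\p[S_j\text{ is a }u_{j-1}u_j\text{-link}\mid\mc F_R]
&\le\sum_{\{u_{j-1},u_j\}\subseteq U\subseteq R_j}(5/4)^{|U|+1}\\
&=(5/4)^3(9/4)^{|R_j|-2}\\
&\le2\prod_{i\in I,\ |i-j|=1}(9/4)^{|S_i|-1}.
\end{align*}
This bound does not depend on the values of $(X,Y)$ on $R$, and each $i\in I$ appears in it for at most two values of $j$. The sets $(S_i)_{i\in I}$ are pairwise disjoint, so the events that they are heavy are independent. Taking expectations and summing over these sets, we obtain
\begin{align*}
\Sigma(\mathbf u)&\le\beta^4\,2^{|J|}\prod_{i\in I}\ \sum_{S\ni u_{i-1},u_i}\beta^{2|S|}(9/4)^{2|S|-2}\,\p[S\text{ is heavy}]\\
&\le\beta^4\,2^{|J|}\prod_{i\in I}\frac{M_{u_{i-1}u_i}^2}{9}.
\end{align*}
The second line uses $\beta^2(9/4)^2\le6$ and Lemma~\ref{lem:links}(1). The geometric mean of this bound over the two choices of $I$ is $\beta^4\prod_{i=1}^\ell(\sqrt2/3)M_{u_{i-1}u_i}$, which proves \eqref{eqn:one-walk}.

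The empty path contributes $1$ to $\Xi(\Phi)$, and the paths with $\ell=0$ contribute $\beta^2n$. Summing \eqref{eqn:one-walk} over $\mathbf u$ and $\ell$, and using $\mathbf 1^{\mathsf T}M^\ell\mathbf 1\le n\|M\|^\ell\le n$, we conclude that
\[\Xi(\Phi)\le1+\beta^4\sum_{\ell\ge0}2^{-\ell}\,\mathbf 1^{\mathsf T}M^\ell\mathbf 1\le1+2\beta^4n\le4n.\qedhere\]
\end{proof}

\section{The main sampling algorithm}\label{sec:algorithm}
Let $\Phi$ satisfy $\|M\|\le1$. As in \cite{WY,LWYZZ,JMP}, we impose the constraints gradually. Call a constraint \emph{narrow} if $8^{|C|}\le2n$, and \emph{wide} otherwise. Let
\[\emptyset=\mc C_0\subset\mc C_1\subset\dots\subset\mc C_{r-1}\subseteq\mc C_r=\mc C,\qquad r\le m+1,\]
where the first $r-1$ steps add the narrow constraints one at a time, and the last step adds all the wide ones. Let $\Phi_j$ be the CSP with constraints $\mc C_j$, and put $\mu_j=\mu_{\mc C_j}$. The interaction matrix of every $\Phi_j$ has norm at most $1$.

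\medskip
\noindent$\boldsymbol{\on{Main}(\Phi,\epsilon)}$: Let $T=\lceil54n^4(m+1)\log(4/(\epsilon\pi_{\min}))\rceil$.
\begin{enumerate}[(M1)]
\item Draw $x$ from $\pi$.
\item For $j=1,\dots,r$, perform rounds until one of them ends with $x$ satisfying $\mc C_j$. A \emph{round} consists of $T$ successive updates $x\leftarrow\on{Return}(\Phi_{j-1},x)$.
\item Output $x$.
\end{enumerate}
\medskip

The subroutine $\on{Return}$ is based on a Markov chain, which we define for an arbitrary atomic CSP $\Phi$. Let $\mc S$ consist of all singletons and all nonempty subsets of the sets $\on{vbl}(C)$. Put $N=|\mc S|$ and $k=\max_{S\in\mc S}|S|$.

\begin{definition}\label{def:state}
A \emph{state} is a triple $s=(x,\gamma,y)$, where $x$ is an assignment to $V$, $\gamma$ is a sequence of sets in $\mc S$, and $y$ is an assignment to $V(\gamma)$, such that:
\begin{enumerate}[(1)]
\item $\gamma$ is a witness path for $(x,y)$.
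\item Every constraint violated by $x$ meets $V(\gamma)$.
\end{enumerate}
The \emph{weight} of the state is $w(s)=\beta^{|V(\gamma)|}\pi(x)\pi(y)$.
\end{definition}

We identify the states in which $\gamma$ is empty with the satisfying assignments. They form a set $\Lambda_0$ of total weight $Z$, on which the normalized weight is $\mu$.

One step of the chain $P$ does nothing with probability $1/2$. Otherwise, it chooses $S\in\mc S$ uniformly at random and, independently, one of the following three moves uniformly at random.
\begin{enumerate}[(S1)]
\item \emph{Grow.} Append $S$ to $\gamma$, and draw $y_v$ from $\pi_v$ independently for each variable $v$ which thereby enters $V(\gamma)$.
\item \emph{Shrink.} If $S$ is the last term of $\gamma$, let $a$ be the number of its variables lying in no earlier term. With probability $\beta^{-a}$, delete the last term and discard the values of $y$ on these $a$ variables.
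\item \emph{Exchange.} If $S=\{v\}$ and $v\in V(\gamma)$, interchange $x_v$ and $y_v$.
\end{enumerate}
If the move does not apply, or its result is not a state, then the chain stays where it is.

\medskip
\noindent$\boldsymbol{\on{Return}(\Phi,x)}$: Given a satisfying assignment $x$, run $P$ from $x$ until the first time $t\ge1$ at which it is in $\Lambda_0$. Output the assignment at that time.
\medskip

The chain $P$ is reversible with respect to $w$. Indeed, suppose that $s$ is obtained from $s'$ by a grow move which draws an assignment $y'$ to $a$ new variables. Then $w(s)=\beta^a\pi(y')w(s')$, and
\[w(s')P(s',s)=\frac{w(s')\pi(y')}{6N}=\frac{\beta^{-a}w(s)}{6N}=w(s)P(s,s').\]
An exchange between distinct states preserves the weight and has probability $1/(6N)$ in each direction. In particular, if $s\ne s'$ are joined by a move and the path in $s$ is at least as long as the path in $s'$, then
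\begin{equation}\label{eqn:conductance}
w(s)P(s,s')\ge\frac{w(s)}{6N\beta^k}.
\end{equation}

\subsection{The distribution of the returns}
Let $Q$ be the transition matrix of $\on{Return}(\Phi,\cdot)$ on $\Lambda_0$. The following proposition is the main step in the analysis. It assumes only the local lemma condition \eqref{eqn:load}.

\begin{proposition}\label{prop:gap}
Suppose that $\Phi$ satisfies \eqref{eqn:load}. Then $\Lambda_0$ lies in a single communicating class of $P$, the chain $Q$ is reversible with respect to $\mu$, and for every $f:\Lambda_0\to\mathbb R$,
\[\on{Var}_\mu(f)\le54n^2N\beta^k\,\langle f,(I-Q)f\rangle_\mu.\]
\end{proposition}

We prove this in Section~\ref{sec:paths}. It makes no claim about the mixing of $P$ from states with defects, and we will not need one.

\subsection{The length of an excursion}
\begin{proposition}\label{prop:excursion}
Suppose that $\Phi$ satisfies \eqref{eqn:load}. If $x$ has distribution $\mu$, then the expected number of steps of $P$ made by $\on{Return}(\Phi,x)$ is at most $\Xi(\Phi)$.
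\end{proposition}
\begin{proof}
Fix $\gamma$. Condition (1) of Definition~\ref{def:state} involves only coordinates in $V(\gamma)$, and condition (2) involves only coordinates outside $V(\gamma)$. So the states with path $\gamma$ have total weight
\[\beta^{|V(\gamma)|}\,\p[\gamma\text{ is a witness path}]\cdot Z_{V(\gamma)}.\]
By Lemma~\ref{lem:LLL}(2), the total weight of all states is at most $Z\cdot\Xi(\Phi)$. Now apply Lemma~\ref{lem:induced} to the communicating class containing $\Lambda_0$.
\end{proof}

\subsection{Analysis of the main algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Satisfiability follows from \eqref{eqn:row} and Lemma~\ref{lem:LLL}. We next show that
\begin{equation}\label{eqn:success}
\mu_{j-1}[\mc C_j\text{ is satisfied}]\ge1/2\quad\text{for }1\le j\le r.
\end{equation}
For $j<r$, this is immediate from Lemma~\ref{lem:LLL}(1). For $j=r$, the same lemma and \eqref{eqn:row} bound the probability of failure by
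\[\sum_{C\text{ wide}}\beta^{|C|}p_C\le\sum_{C\text{ wide}}8^{-|C|}\cdot16^{|C|}p_C\le\frac1{2n}\cdot n=\frac12.\]

The chain is run only on $\Phi_0,\dots,\Phi_{r-1}$, whose constraints are narrow. For these CSPs, $\beta^k\le2^k\le n$ and $N\le n(m+1)$. By Proposition~\ref{prop:gap}, the corresponding chains $Q$ have spectral gap at least $(54n^4(m+1))^{-1}$, and their holding probabilities are at least $1/2$. Put $\delta=\epsilon/4$. By \eqref{eqn:uniform}, conditioned on the past, the assignment at the end of a round of stage $j$ has a distribution between $(1-\delta)\mu_{j-1}$ and $(1+\delta)\mu_{j-1}$.

Conditioning further on the success of the round, and then averaging over the past, we see that the output of stage $j$ has a distribution between $\frac{1-\delta}{1+\delta}\mu_j$ and $\frac{1+\delta}{1-\delta}\mu_j$. Both factors lie in $[1-\epsilon,1+\epsilon]$. The case $j=r$ gives the required accuracy.

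We turn to the running time. By \eqref{eqn:success}, each round fails with conditional probability at most $(1+\delta)/2\le2/3$. The first round of stage $j$ starts at $x$ with probability at most $2\mu_{j-1}(x)$. For $i\ge2$, the probability that the $i$th round takes place and starts at $x$ is at most $(2/3)^{i-2}\cdot2\mu_{j-1}(x)$. So the expected number of rounds of stage $j$ which start at $x$ is at most $8\mu_{j-1}(x)$. Since $\mu_{j-1}$ is stationary for $Q$, Propositions~\ref{prop:excursion} and~\ref{prop:witness} show that the expected number of steps of $P$ in this stage is at most
\[8T\cdot\Xi(\Phi_{j-1})\le32nT.\]

Finally, each step takes expected polynomial time. We can compute $h_S$ for each of the at most $N$ sets $S\in\mc S$ with $S\subseteq V(\gamma)$ and $|S|\geq2$, and hence find all links in $V(\gamma)$. Condition (W2) is then checked by computing the possible values of $u_0,u_1,\dots$ in turn. The other conditions in Definition~\ref{def:state} are checked directly.
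\end{proof}

\section{Canonical paths: Proof of Proposition~\ref{prop:gap}}\label{sec:paths}
\subsection{Preliminaries}
Fix an atomic CSP satisfying \eqref{eqn:load}. Fix also a linear order on $V$ and one on the subsets of $V$. Every choice below is resolved using these orders.

Let $\xi,\eta$ be satisfying assignments. We construct a walk in the state space from $\xi$ to $\eta$. The construction maintains a sequence of sets $\gamma$, initially empty, and a pair of full assignments $(x,x^*)$, initially $(\xi,\eta)$. The pair is changed only by \emph{exchanging} a variable $v$, that is, by interchanging $x_v$ and $x_v^*$. Therefore
\begin{equation}\label{eqn:invariant}
\{x_v,x_v^*\}=\{\xi_v,\eta_v\}\quad\text{for all }v\in V\text{ and at all times}.
\end{equation}
In particular, the active constraints, heavy sets, and links are the same for $(x,x^*)$ as for $(\xi,\eta)$.

The \emph{components} of a set $K\subseteq V$ are the connected components of the hypergraph on $K$ whose edges are the heavy subsets of $K$; an isolated variable is a component. We call $K$ \emph{connected} if it has exactly one component. Every component is itself connected.

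\subsection{Constructing the path}
We use the following recursive procedure.

\medskip
\noindent$\boldsymbol{\on{Unwind}(K,S)}$: The input is a connected set $K$ and a set $S\in\mc S$ with $S\cap K\ne\emptyset$.
\begin{enumerate}[(U1)]
\item Append $S$ to $\gamma$.
\item For each component $K'$ of $K\setminus S$ in turn, choose $S'$ to be inclusion-minimal among the heavy subsets of $K$ which intersect both $S\cap K$ and $K'$, and call $\on{Unwind}(K',S')$.
\item Exchange the variables of $S\cap K$, one at a time.
\item Delete the last term of $\gamma$, which is $S$.
\end{enumerate}
\medskip

The set $S'$ in (U2) exists. Indeed, since $K$ is connected, some heavy subset of $K$ intersects both $K'$ and $K\setminus K'$. It cannot be contained in $K\setminus S$, because $K'$ is a component of $K\setminus S$.

The \emph{schedule} of $(\xi,\eta)$ is the list of operations (appends, exchanges, and deletions) obtained by calling $\on{Unwind}(K,\{\min K\})$ for each component $K$ of $V$ in turn. By induction on $|K|$, a call $\on{Unwind}(K,S)$ together with its subcalls exchanges each variable of $K$ exactly once, and no others. Hence the schedule ends with $(x,x^*)=(\eta,\xi)$ and $\gamma$ empty. Every call exchanges at least one variable in its own step (U3). So there are at most $n$ calls, and the schedule has at most $L=3n$ operations.

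\begin{lemma}\label{lem:valid}
After every operation of the schedule, $\gamma$ is a witness path for $(x,x^*)$, and every constraint violated by $x$ or by $x^*$ meets $V(\gamma)$.
\end{lemma}
\begin{proof}
Say that a call is \emph{open} if it has performed (U1) but not (U4). If $\gamma=(S_0,\dots,S_\ell)$ is nonempty, then the open calls are $\on{Unwind}(K_i,S_i)$ for $0\le i\le\ell$. Here $K_0$ is a component of $V$ and $S_0$ is a singleton. For $i\ge1$, the set $K_i$ is a component of $K_{i-1}\setminus S_{i-1}$, and $S_i\subseteq K_{i-1}$.

If $j\ge i+2$, then $S_j\subseteq K_{j-1}\subseteq K_{i+1}\subseteq K_i\setminus S_i$. This proves (W1). For $1\le i\le\ell$, choose $u_{i-1}\in S_i\cap S_{i-1}\cap K_{i-1}$, and choose $u_\ell\in S_\ell\cap K_\ell$. Then $S_0=\{u_0\}$. For $i\geq1$, the set $S_i$ contains both $u_{i-1}\in S_{i-1}\cap K_{i-1}$ and $u_i\in K_i$. These two variables are distinct, since $K_i$ is disjoint from $S_{i-1}$. Any heavy subset of $S_i$ containing both of them intersects $S_{i-1}\cap K_{i-1}$ and $K_i$, and so equals $S_i$ by the minimality in (U2). Thus $S_i$ is a $u_{i-1}u_i$-link, which proves (W2).

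Now let $C$ be a constraint which does not meet $V(\gamma)$. If $C$ is not active, then $x$ and $x^*$ satisfy it by \eqref{eqn:invariant}. Suppose that $C$ is active, so that $E=\on{vbl}(C)$ is heavy. We claim that $E\subseteq K$ for some call $\on{Unwind}(K,S)$ of the schedule which is not open. Since $E$ is heavy, it lies in a component of $V$. If the corresponding call is not open, we are done; otherwise $E\subseteq K_0$. Whenever $E\subseteq K_i$, the set $E$ is a heavy subset of $K_i\setminus S_i$, and so lies in one component of $K_i\setminus S_i$. Either the call for that component is not open, or $i<\ell$ and $E\subseteq K_{i+1}$. The claim follows by iteration.

A call which is not open has either not started or has finished. So either none or all of the variables in $E$ have been exchanged. The restriction of $(x,x^*)$ to $E$ therefore agrees with that of $(\xi,\eta)$ or that of $(\eta,\xi)$, and both $x$ and $x^*$ satisfy $C$.
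\end{proof}

Let $s_t(\xi,\eta)$ be the triple $(x,\gamma,x^*|_{V(\gamma)})$ after $t$ operations, for $t$ at most the length of the schedule. By Lemma~\ref{lem:valid}, it is a state. Consecutive states are equal or are joined by one of the moves (S1)--(S3). We have thus constructed a walk of length at most $L$ from $\xi$ to $\eta$.

\subsection{Congestion}
\begin{lemma}\label{lem:congestion}
For every state $s$ and every $t\geq0$,
\[\sum_{(\xi,\eta):\ s_t(\xi,\eta)=s}\mu(\xi)\mu(\eta)\le\frac{w(s)}Z.\]
\end{lemma}
\begin{proof}
Write $s=(x,\gamma,y)$. Map each pair $(\xi,\eta)$ in the sum to the value of $x^*$ after $t$ operations. This map is injective. Indeed, by \eqref{eqn:invariant}, $x$ and $x^*$ determine the heavy sets of $(\xi,\eta)$. These determine the schedule, and undoing the exchanges among its first $t$ operations recovers $(\xi,\eta)$.

Exchanges preserve the product $\pi(x)\pi(x^*)$, so $\pi(\xi)\pi(\eta)=\pi(x)\pi(x^*)$. The assignment $x^*$ agrees with $y$ on $V(\gamma)$, and by Lemma~\ref{lem:valid} it satisfies every constraint which does not meet $V(\gamma)$. The assignments with these two properties have total probability $\pi(y)Z_{V(\gamma)}$. By Lemma~\ref{lem:LLL}(2), the sum is therefore at most
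\[\frac{\pi(x)\pi(y)Z_{V(\gamma)}}{Z^2}\le\frac{\beta^{|V(\gamma)|}\pi(x)\pi(y)}{Z}=\frac{w(s)}Z.\qedhere\]
\end{proof}

\subsection{Rapid mixing of the induced chain}
\begin{proof}[Proof of Proposition~\ref{prop:gap}]
The walks constructed above show that $\Lambda_0$ lies in one communicating class $\Lambda$ of $P$. We apply Lemma~\ref{lem:induced} to this class. It shows that $Q$ is reversible with respect to $\mu$, and it provides an extension $F$ of $f$ to $\Lambda$.

Let $e=\{s,s'\}$ be a pair of distinct states joined by a move, labelled so that the path in $s$ is at least as long as the path in $s'$. Let $\lambda(e)$ be the expected number of times that the walk from $\xi$ to $\eta$ traverses $e$, when $\xi$ and $\eta$ are independent samples from $\mu$. If the $t$th step traverses $e$, then the walk is at $s$ at time $t-1$ or at time $t$. By Lemma~\ref{lem:congestion} and \eqref{eqn:conductance},
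\[\lambda(e)\le\frac{2L\,w(s)}Z\le\frac{12LN\beta^k}{Z}\,w(s)P(s,s').\]
Applying the Cauchy--Schwarz inequality along each walk, we obtain
\begin{align*}
\on{Var}_\mu(f)&=\frac12\sum_{\xi,\eta}\mu(\xi)\mu(\eta)\big(F(\xi)-F(\eta)\big)^2\\
&\le\frac L2\sum_{e=\{s,s'\}}\lambda(e)\big(F(s)-F(s')\big)^2\\
&\le\frac{6L^2N\beta^k}Z\sum_{\{s,s'\}}w(s)P(s,s')\big(F(s)-F(s')\big)^2\\
&=54n^2N\beta^k\,\langle f,(I-Q)f\rangle_\mu.
\end{align*}
The last line uses Lemma~\ref{lem:induced}, $w(\Lambda_0)=Z$, and $L=3n$.
\end{proof}

\section{Proofs of the corollaries and of Proposition~\ref{prop:hard}}\label{sec:finish}

\begin{proof}[Proof of Corollary~\ref{cor:degenerate}]
By repeatedly deleting a vertex of minimum degree, we can orient the primal graph so that every out-degree is at most $\alpha$. Let $B_{uv}=M_{uv}$ if $u\to v$ is an edge, and $B_{uv}=0$ otherwise. Then $M=B+B^{\mathsf T}$. By the Cauchy--Schwarz inequality, for every $f\in\mathbb R^V$,
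\[\|Bf\|_2^2\le\alpha\sum_{u,v}M_{uv}^2f_v^2=\alpha\sum_vf_v^2\sum_{C\ni v}(|C|-1)16^{|C|}p_C\le\alpha\sigma k16^k\|f\|_2^2.\]
Hence $\|M\|^2\le4\alpha\sigma k16^k\le1$, and Theorem~\ref{thm:spectral} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planar}]
Let $U\subseteq V$. For each constraint with at least two variables in $U$, choose a uniformly random pair of these variables. The chosen pairs form a simple graph on $U$ which is a minor of the incidence graph, and so has at most $3|U|$ edges. Each edge of the primal graph inside $U$ is chosen with probability at least $\binom k2^{-1}$. Therefore $U$ spans at most $3\binom k2|U|$ edges of the primal graph. It follows that the primal graph is $3k^2$-degenerate. Since $\sigma\le p\Delta$, Corollary~\ref{cor:degenerate} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coloring}]
An edge is monochromatic with probability $q^{1-k}$, so $\sigma\le dq^{1-k}$. Since $4k\cdot16^k\le2^{11(k-1)}$ for all $k\ge2$, Corollary~\ref{cor:degenerate} applies.
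\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Sly and Sun \cite{SS} proved the following. If $\alpha\ge3$ and $\lambda>\lambda_c(\alpha)=(\alpha-1)^{\alpha-1}/(\alpha-2)^\alpha$, then, unless $\mathbf{NP}=\mathbf{RP}$, there is no FPRAS on $\alpha$-regular graphs $G$ for
\[Z_G(\lambda)=\sum_{I\text{ independent in }G}\lambda^{|I|}.\]
Note that $\lambda_c(\alpha)=(e+o(1))/\alpha$ as $\alpha\to\infty$.

Let $q=\lfloor\alpha/3\rfloor$. Given an $\alpha$-regular graph $G$ on $n$ vertices, place a uniform variable in $[q]$ on each vertex, and forbid the two ends of each edge from both taking the value $1$. The number of satisfying assignments is $(q-1)^nZ_G(1/(q-1))$, and $1/(q-1)>3/\alpha>\lambda_c(\alpha)$ for large $\alpha$. The primal graph is $G$, which is $\alpha$-degenerate. For large $\alpha$, we have $\sigma\alpha=\alpha^2/q^2\le10$ and $\|M\|=16\alpha/q\le50$. This rules out an FPRAS.

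The class of CSPs in the proposition is closed under deleting constraints, and its members satisfy \eqref{eqn:load} for large $\alpha$. By the reduction in Section~\ref{sub:counting}, a polynomial time approximate sampler for this class would therefore give an FPRAS.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ach} D.~Achlioptas, \emph{A sampling Lov\'asz Local Lemma}, arXiv:2609.18712, 2026.

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{vdB} J.~van den Berg, \emph{A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet}, Comm. Math. Phys. 152 (1993).

\bibitem{BGGGS} I.~Bez\'akov\'a, A.~Galanis, L.~A.~Goldberg, H.~Guo, and D.~\v{S}tefankovi\v{c}, \emph{Approximation via correlation decay when strong spatial mixing fails}, SIAM J. Comput. 48 (2019).

\bibitem{DGJ} M.~Dyer, L.~A.~Goldberg, and M.~Jerrum, \emph{Matrix norms and rapid mixing for spin systems}, Ann. Appl. Probab. 19 (2009).

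\bibitem{DGM} M.~Dyer, C.~Greenhill, and H.~M\"uller, \emph{Counting independent sets in graphs with bounded bipartite pathwidth}, Random Structures Algorithms 59 (2021).

\bibitem{Eft} C.~Efthymiou, \emph{Spectral independence beyond uniqueness using the topological method}, arXiv:2211.03753, 2022.

\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and finite sets, North-Holland, 1975.

\bibitem{FGYZ} W.~Feng, H.~Guo, Y.~Yin, and C.~Zhang, \emph{Fast sampling and counting $k$-SAT solutions in the local lemma regime}, J. ACM 68 (2021).

\bibitem{FHY} W.~Feng, K.~He, and Y.~Yin, \emph{Sampling constraint satisfaction solutions in the local lemma regime}, STOC 2021.

\bibitem{GGW} A.~Galanis, H.~Guo, and J.~Wang, \emph{Inapproximability of counting hypergraph colourings}, ACM Trans. Comput. Theory 14 (2023).

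\bibitem{GZ} H.~Guo and X.~Zhang, \emph{Approximating spin systems on planar graphs}, arXiv:2608.06172, 2026.

\bibitem{Hay} T.~P.~Hayes, \emph{A simple condition implying rapid mixing of single-site dynamics on spin systems}, FOCS 2006.

\bibitem{HWY} K.~He, C.~Wang, and Y.~Yin, \emph{Sampling Lov\'asz local lemma for general constraint satisfaction solutions in near-linear time}, FOCS 2022.

\bibitem{JMP} V.~Jain, C.~Mizgerd, and H.~T.~Pham, \emph{A general counting and sampling Lov\'asz local lemma}, arXiv:2609.23671, 2026.

\bibitem{JPV} V.~Jain, H.~T.~Pham, and T.~D.~Vuong, \emph{On the sampling Lov\'asz Local Lemma for atomic constraint satisfaction problems}, arXiv preprint, 2021.

\bibitem{JS} M.~Jerrum and A.~Sinclair, \emph{Approximating the permanent}, SIAM J. Comput. 18 (1989).

\bibitem{LP} D.~A.~Levin and Y.~Peres, \emph{Markov chains and mixing times}, 2nd ed., American Mathematical Society, 2017.

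\bibitem{LWYZZ} H.~Liu, C.~Wang, Y.~Yin, Y.~Zhang, and C.~Zhou, \emph{A counting and sampling Lov\'asz Local Lemma}, arXiv:2608.08616, 2026.

\bibitem{McQ} C.~McQuillan, \emph{Approximating Holant problems by winding}, arXiv:1301.2880, 2013.

\bibitem{Moi} A.~Moitra, \emph{Approximate counting, the Lov\'asz local lemma, and inference in graphical models}, J. ACM 66 (2019).

\bibitem{MT} R.~A.~Moser and G.~Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM 57 (2010).

\bibitem{ST} D.~Saxton and A.~Thomason, \emph{Hypergraph containers}, Invent. Math. 201 (2015).

\bibitem{SS} A.~Sly and N.~Sun, \emph{Counting in two-spin models on $d$-regular graphs}, Ann. Probab. 42 (2014).

\bibitem{WY} C.~Wang and Y.~Yin, \emph{A sampling Lov\'asz local lemma for large domain sizes}, FOCS 2024.

\end{thebibliography}

\end{document}
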